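\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fJ}{\mathfrak{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\QED}{\hfill\textbf{Q.E.D.}\smallskip}
\newcommand{\st}[1]{\smallskip\noindent\textbf{#1}:}
\newcommand{\pf}[1]{\smallskip\noindent\textsl{#1}:}

\begin{document}
\title{The phase diagram of the Lloyd model on the Bethe lattice:\\ One critical disorder, one pair of mobility edges}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
The Anderson model on the regular tree with branching number $K$ is studied for Cauchy disorder of width $\gamma$. Its phase diagram is determined for every $K\ge4$ and every $\gamma>0$. There is a single critical disorder $\gamma_c$. For $\gamma\ge\gamma_c$ the spectrum is pure point. For $\gamma<\gamma_c$ it is purely absolutely continuous on one interval $(-E_c(\gamma),E_c(\gamma))$ and pure point outside it, with $E_c$ real analytic. The phase boundary is the level set $K\Lambda=1$ of the Perron eigenvalue $\Lambda(E,\gamma)$ of an explicit positive operator, and the main step is to show that $\partial_E\Lambda<0$ at every point of this set with $E>0$. Also obtained are a variational principle and explicit bounds for $\gamma_c$, and a proof that the transition is re-entrant. Uniqueness of the mobility edge was previously known only for unspecified large $K$, in a window of disorder strengths of order $K\ln K$. The cases $K=2,3$ remain open.
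\end{abstract}

\section{Introduction}

The Bethe lattice is the setting in which Abou-Chacra, Anderson and Thouless \cite{AAT,AT} developed the self-consistent theory of localization. They located the transition by a linear stability analysis of the localized state. The phase diagram that goes with their theory has one interval of extended states around the band center, which closes at one critical disorder.

Parts of this picture are theorems. Localization holds at strong disorder and at large energies \cite{AM,Aiz}, and extended states exist at weak disorder \cite{Klein,AW,DS}. Aizenman and Warzel \cite{AW} gave nearly complementary criteria for the two phases, and asked for a proof that the remaining borderline set is a curve. Bapst \cite{Bapst} located the transition asymptotically as $K\to\infty$. The strongest result known to us is that of Aggarwal and Lopatto \cite{AL}, who proved the existence of sharp mobility edges, and counted them, for a broad class of densities. Their theorem needs $K$ to exceed an unspecified constant. It also needs the disorder to be of order $K\ln K$ and to stay a fixed fraction below its critical value.

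The obstacle to a complete phase diagram is monotonicity. A stability criterion does not by itself prevent the two phases from alternating several times as the energy increases.

Kiessling, Altshuler and Yuzbashyan \cite{KAY} met the same obstacle in the Eliashberg theory of superconductivity. They described the critical surface by the top eigenvalue of a compact operator, obtained a positive eigenvector from the Krein--Rutman theorem, and used the shape of that eigenvector to fix the sign of the first-order perturbation formula. This made the critical temperature unique at sufficiently large coupling. We carry their strategy over to the localization transition, for the Cauchy disorder of Lloyd \cite{Lloyd}. In place of their rearrangement inequality we use two other arguments:

(i) near the band center, the Fourier transform of the eigenfunction is shown to be close to a logarithm;

(ii) away from it, the eigenvalue problem is resummed exactly onto a half-line, where the perturbation formula has a kernel of one sign.

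\noindent
The two arguments together cover all energies and all disorder strengths once $K\ge4$. We next define the model and list the results. The proofs follow.

\section{The Lloyd model}\label{sec:model}

On the tree in which every vertex has $K+1\ge3$ neighbors, let
\[
(H\psi)(x)=\sum_{y\sim x}\psi(y)+V_x\psi(x),
\]
where the $V_x$ are independent with density $\gamma/(\pi(t^2+\gamma^2))$. The spectrum of $H$ is almost surely $\RR$. The expected phase diagram is the following.

\st{Conjecture 1} \textsl{There is a $\gamma_c>0$ such that all states are localized for $\gamma\ge\gamma_c$, while for $\gamma<\gamma_c$ there are exactly two mobility edges $\pm E_c(\gamma)$, with extended states between them.}
\smallskip

For non-real $\zeta$, let $C(\zeta)$ be the law with density $\rho_\zeta(x)=|\Im\zeta|/(\pi|x-\zeta|^2)$. Parameters in the same half-plane add under independent sums, and inversion sends $C(\zeta)$ to $C(1/\zeta)$. Given $E$ and $\gamma$, define $p$ by
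\begin{equation}\label{eq:p}
z:=E+i\gamma=p+K/p,\qquad |p|>\sqrt K .
\end{equation}
Throughout we write
\[
p=|p|e^{i\theta},\quad g=\tfrac1p,\quad r=|g|,\quad q=r^2,\quad \mu=\tfrac{|p|}{K},\quad w=p+g=u+iv .
\]
Here $0<\theta<\pi$, and $E>0$ means $\theta<\pi/2$.

The Green function $\Gamma$ of $E-H$ at the root of a forward subtree obeys
\begin{equation}\label{eq:rec}
\Gamma_x=\Big(E-V_x-\sum_{y\ \text{child of}\ x}\Gamma_y\Big)^{-1}.
\end{equation}
By \eqref{eq:p}, the law $C(g)$ is a real fixed point of \eqref{eq:rec}. Along a path, the recursion then becomes the Markov chain $x\mapsto1/(X-x)$, where $X$ has law $C(z-(K-1)g)=C(w)$. Its transfer operator is $\fT=\fP\fJ$, with
\begin{equation}\label{eq:T}
(\fP h)(x)=\int\rho_w(x+y)h(y)\,dy,\qquad (\fJ h)(x)=\frac{h(1/x)}{|x|}.
\end{equation}
Thus $(\fT h)(x)=\EE\,|\Gamma|h(\Gamma)$ for $\Gamma=1/(X-x)$. Up to conventions, this is the operator of \cite{AAT,Bapst,AL}.

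We let $\fT$ act on the space $\mathcal X$ of functions $h$ for which $\langle x\rangle h(x)$ extends continuously to the circle $\RR\cup\{\infty\}$. Here $\langle x\rangle=\sqrt{1+x^2}$, and the norm is $\sup\langle x\rangle|h|$. The spectral radius of $\fT$ is denoted by $\Lambda(E,\gamma)$. A point $(E,\gamma)$ is called \textsl{critical} if $K\Lambda(E,\gamma)=1$.

\section{Main results}

Our main result establishes Conjecture 1 for all $K\ge4$.

\st{Theorem 1} \textsl{Let $K\ge4$. There are a number $\gamma_c>0$ and a real analytic function $E_c:(0,\gamma_c)\to(0,\infty)$ with the following properties.}

(i) \textsl{If $\gamma<\gamma_c$, then almost surely the spectrum of $H$ is purely absolutely continuous in $|E|<E_c(\gamma)$ and pure point in $|E|\ge E_c(\gamma)$.}

(ii) \textsl{If $\gamma\ge\gamma_c$, then almost surely the spectrum is pure point.}

(iii) \textsl{$E_c(\gamma)\to0$ as $\gamma\uparrow\gamma_c$.}
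\smallskip

We first connect $\Lambda$ with the spectral type. This step is preparatory, and rests on \cite{SW,AW}.

\st{Theorem 2} \textsl{Let $K\ge2$ and $\gamma>0$. Almost surely the spectrum is pure point on every open interval on which $K\Lambda<1$, and purely absolutely continuous on every open interval on which $K\Lambda>1$.}
\smallskip

The core of the paper is the next statement.

\st{Theorem 3} \textsl{Let $K\ge4$. At every critical point with $E>0$ one has $\partial_E\Lambda<0$.}
\smallskip

At the band center the problem is self-adjoint, and $\gamma_c$ has a variational characterization. With the Bessel functions $K_0$ and $Y_0$, put
\[
\mathfrak c(t)=K_0(2\sqrt t)-\tfrac\pi2Y_0(2\sqrt t),\qquad
\mathfrak s(t)=K_0(2\sqrt t)+\tfrac\pi2Y_0(2\sqrt t).
\]

\st{Theorem 4} \textsl{Let $K\ge2$ and $E=0$. Then $\Lambda(0,\gamma)$ is the largest eigenvalue of the compact self-adjoint operator on $L^2(0,\infty)$ with kernel $\frac2\pi e^{-kv/2}\mathfrak c(kk')e^{-k'v/2}$. It decreases strictly with $\gamma$, and it equals $1/K$ at exactly one value $\gamma_c$. Moreover,}
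\begin{equation}\label{eq:bounds}
\Big|\Lambda(0,\gamma)-\frac{2}{\pi v}\Big(\ln v+\sqrt{\ln^2v+\pi^2/6}\Big)\Big|\le\frac{2.3}{v^4}.
\end{equation}

For $K=4$, evaluating \eqref{eq:bounds} at $v=14.28$ and $v=14.30$ gives $14.07<\gamma_c<14.10$.

By Theorem 1 the phase boundary in $E>0$ is a graph over $\gamma$. It is not a graph over $E$.

\st{Corollary 1} \textsl{Let $K\ge4$. For small $\gamma$ one has $E_c(\gamma)\ge K+1+\frac12\sqrt{K\gamma}$, while $E_c(\gamma)\to K+1$ as $\gamma\downarrow0$. Hence an energy slightly above $K+1$ is localized at very weak disorder, extended at some intermediate disorder, and localized again at strong disorder.}
\smallskip

We now turn to the proofs. All decimal constants are rounded in the safe direction.

\section{Stability analysis of the localized state}

\subsection{The Perron eigenvalue}

\st{Proposition 1} \textsl{$\Lambda$ is a simple eigenvalue of $\fT$, with an eigenfunction $f$ such that $\inf\langle x\rangle f>0$. It is even in $E$ and real analytic in $(E,\gamma)$. With $F=\fJ f$ and the $L^2(\RR)$ pairing,}
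\begin{equation}\label{eq:HF}
d\Lambda=\langle F,(d\fP)F\rangle/\langle F,f\rangle .
\end{equation}
\textsl{Finally, $\Lambda\le Cr(1+\ln(1/q))$, so that $\Lambda\to0$ as $|z|\to\infty$.}

\pf{Proof} The map $\fJ$ is an isometry of $\mathcal X$. In $\langle x\rangle(\fP h)(x)$, the region $|y|<|x|/2$ contributes $O(\|h\|\ln|x|/|x|)$ as $|x|\to\infty$, and the rest of the kernel concentrates at $y\approx-x$. So $\fP$ is bounded on $\mathcal X$, and $\langle x\rangle\fP h$ tends to the value of $\langle y\rangle h$ at infinity. The rate depends only on $\|h\|$ and on the modulus of continuity at infinity.

Since $|\rho_w'|\le\rho_w/v$, the image of the unit ball under $\fP$ is uniformly Lipschitz on $\RR$. Its image under $\fJ\fP$ is therefore equicontinuous at infinity. By Arzel\`a--Ascoli, $\fP\fJ\fP$ is compact, and hence so is $\fT^2$.

Moreover, $\fT^2$ maps nonzero nonnegative functions into the interior of the positive cone. By the Krein--Rutman theorem \cite{KR}, $\Lambda^2$ is an algebraically simple eigenvalue of $\fT^2$, with an eigenfunction $f$ in that interior. As $\fT f$ is another positive eigenfunction, $\fT f=\Lambda f$.

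The operator $\fP$ is real analytic in $(u,v)$, so $\Lambda$ is too \cite{Kato}. Evenness follows from the reflection $x\mapsto-x$. Both $\fP$ and $\fJ$ are symmetric for the $L^2$ pairing, so $F$ is the left eigenfunction. This gives \eqref{eq:HF}.

For the last claim take $h=1/|x-p|$, for which $\fJ h=r/|x-g|$. Split the integral for $\fT h$ at $|y-\Re g|=|x-p|/2$. The outer part is at most $2rh(x)$. On the inner part $\rho_w(x+y)\le Cv/|x-p|^2$, and $v/|\Im g|=(1-q)/q$. Hence $\fT h\le Cr(1+\ln(1/q))h$, which bounds $\Lambda$. \QED

\subsection{Proof of Theorem 2}

\textsl{Localization.} Let $K\Lambda<1$. Since $C(g)$ is a fixed point, Kolmogorov's extension theorem provides real variables $\Gamma_x$ on the rooted tree that satisfy \eqref{eq:rec}. Those at any given depth are independent with law $C(g)$, and are independent of the potential at smaller depths.

Let $\psi(x)$ be the product of the $\Gamma$'s on the path from the root $0$ to $x$. Then $(E-H)\psi=\delta_0$. For $x$ at depth $n$,
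\[
\EE\,f(\Gamma_0)|\psi(x)|=\int\rho_g\,\fT^{n+1}f=\Lambda^{n+1}\int\rho_g f .
\]
Summing over $x$ shows that $\psi\in\ell^1\subset\ell^2$ almost surely.

Joining $K+1$ copies at a vertex $o$ gives $\delta_o\in\operatorname{Ran}(H-E)$ on the full tree. So the spectral measure $\nu_o$ of $\delta_o$ satisfies $\int(t-E)^{-2}\nu_o(dt)<\infty$ almost surely. By the Simon--Wolff theorem \cite{SW}, if this holds for almost every $E$ in an interval, then $\nu_o$ is almost surely pure point there. The vertex $o$ was arbitrary.

\smallskip
\textsl{Delocalization.} Let $G$ be the Green function of the rooted tree at $E+i0$, and let
\[
\varphi(s)=\lim_{|x|\to\infty}|x|^{-1}\ln\EE|G(0,x)|^s .
\]
We use two results of \cite{AW}, whose hypotheses include the Cauchy law.

(a) For almost every $E$ with $\lim_{s\uparrow1}\varphi(s)>-\ln K$, one has $\Im G(0,0)\ne0$ almost surely (Theorem 2.5 there).

(b) If the diagonal Green functions at all vertices are almost surely non-real for almost every $E$ in an interval, then the spectrum is purely absolutely continuous there (Proposition 2.2 there).

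\noindent
By \eqref{eq:rec}, non-reality passes from the rooted tree to the full tree.

Let $K\Lambda>1$, and let $E$ be outside the exceptional null sets. By \eqref{eq:rec}, the probability that $\Gamma(E+i0)$ is real equals its own $K$-th power. Suppose it is $1$.

For $k,\eta>0$, the function $e^{-ik\Gamma(E+i\eta)}$ is bounded and analytic in each $-V_x$ in the upper half-plane. Averaging therefore replaces $-V_x$ by $i\gamma$, as in \cite{Lloyd}. Letting $\eta\downarrow0$ shows that $\Gamma(E+i0)$ has law $C(g)$. Consequently, for $x$ at depth $n$,
\[
\EE|G(0,x)|^s=\int\rho_g(y)|y|^s(\fT_s^n1)(y)\,dy,\qquad \fT_sh:=\fP\big[|y|^{-s}h(1/y)\big].
\]

Let $f_\delta$ be the restriction of $f$ to $\delta^2<|x|<1/\delta$. On that set,
\[
\fT(f-f_\delta)\le C\delta\langle x\rangle^{-2}+C\delta^2\le C'\delta f .
\]
So $\fT_sf_\delta\ge\delta^{1-s}(\Lambda-C'\delta)f_\delta$, and $\varphi(s)\ge\ln[\delta^{1-s}(\Lambda-C'\delta)]$. Letting $s\uparrow1$ and then $\delta\downarrow0$ contradicts (a). Thus $\Gamma(E+i0)$ is almost surely non-real, and (b) applies. \QED

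\section{A lower bound on $\Lambda$}

\st{Proposition 2} \textsl{For $r<\lambda\le1$,}
\begin{equation}\label{eq:LB}
\frac\Lambda r\ge\frac{4\sin^2\theta}{(1-\lambda)^2+4\lambda\sin^2\theta}\Big(1-\frac{q(1-\lambda)^2}{(\lambda-q)^2}\Big).
\end{equation}
\textsl{Hence $\Lambda>r$, and $\mu>1$ at every critical point. If $K\ge4$ and $\frac\pi4\le\theta\le\frac\pi2$, then $\mu\ge1.6$ at every critical point.}

\pf{Proof} We use the standard change-of-measure argument. Put $p'=\lambda p$ and $w'=p'+1/p'=u'+iv'$. The number $\int\rho_{1/p'}\fT^nf$ is an expectation for the chain $x\mapsto1/(X-x)$ started from $C(1/p')$. Change the law of each $X$ from $C(w)$ to $C(w')$.

The new chain is stationary, with $\EE\ln|x|=\ln(r/\lambda)$. The relative entropy per step is $\ln\big(|w'-\bar w|^2/4vv'\big)$. Jensen's inequality and $n\to\infty$ give
\[
\Lambda\ge\frac r\lambda\,\frac{4vv'}{|w'-\bar w|^2},
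\]
which is \eqref{eq:LB}. As $\lambda\uparrow1$, the right side of \eqref{eq:LB} is $1/\lambda+O((1-\lambda)^2)$. So $\Lambda>r$.

At a critical point, $\Lambda/r=\mu$ and $q=(K\mu)^{-2}$. For the last claim take $\lambda=0.4$, so that
\[
\mu\ge1.724\,\big(1-0.36\,q/(0.4-q)^2\big).
\]
Starting from $\mu>1$, this gives successively $\mu>1.38$, $\mu>1.57$ and $\mu>1.6$. \QED

For later use we record that
\[
\frac{dp}{dz}=\frac1{1-Kg^2},\qquad \frac{dw}{dz}=\frac{1-g^2}{1-Kg^2}.
\]
We denote their arguments by $-\beta'$ and $-\beta$, respectively. For $0<\theta\le\pi/2$,
\begin{equation}\label{eq:beta}
0\le\beta\le\beta',\qquad\tan\beta'=\frac{Kq\sin2\theta}{1-Kq\cos2\theta},\qquad\sin\beta'\le Kq .
\end{equation}

\section{Monotonicity near the band center}

\subsection{Fourier variables, and the proof of Theorem 4}

The classical integrals \cite{GR}
\[
\int_0^\infty\cos x\,\cos\frac tx\,\frac{dx}x=\mathfrak c(t),\qquad
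\int_0^\infty\sin x\,\sin\frac tx\,\frac{dx}x=\mathfrak s(t)
\]
show that $\fJ$ has kernel $\frac2\pi\mathfrak c(kk')$ in the cosine transform and $\frac2\pi\mathfrak s(kk')$ in the sine transform. Their truncations are bounded by logarithms, which justifies this for the exponentially decaying transforms met below. Let $c_{\rm E}$ be Euler's constant.

\st{Lemma 1} \textsl{For $t>0$ one has $|\mathfrak s(t)|\le1.2\,t^{1/2}$ and $|\mathfrak c(t)+\ln t+2c_{\rm E}|\le0.6\,t^{3/2}$.}

\pf{Proof} The functions $\mathfrak c$ and $\mathfrak s$ are the sums of $t^n(2\psi(n+1)-\ln t)/n!^2$ over even and odd $n$, respectively, where $\psi$ is the digamma function.

For $t\le1$, the odd terms divided by $t^{1/2}$ are positive. They contribute at most $1.123$ for $n=1$, $0.070$ for $n=3$, and $0.001$ for the rest.

For $t\le4$, the even terms with $n\ge2$ divided by $t^{3/2}$ are positive. They contribute at most $0.463$ for $n=2$, $0.091$ for $n=4$, and $0.003$ for the rest.

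For larger $t$ use $|Y_0(x)|\le\sqrt{2/\pi x}$, $K_0(2)<0.12$ and $K_0(4)<0.02$. \QED

For $k>0$ put $\phi(k)=\int F(x)e^{-ikx}dx=A-iB$, with $A$ and $B$ real. Since $\rho_w(x)=\frac1\pi\Re\int_0^\infty e^{ik(w-x)}dk$, formula \eqref{eq:HF} becomes
\begin{equation}\label{eq:HFF}
\langle F,f\rangle\,d\Lambda=-\frac1\pi\Im\Big[dw\int_0^\infty k\,\phi(k)^2e^{ikw}dk\Big].
\end{equation}

\pf{Proof of Theorem 4} At $E=0$ we have $w=iv$, and $v=|p|-1/|p|$ increases with $\gamma=|p|-K/|p|$. By simplicity $f$ is even, so $\phi$ is real, and \eqref{eq:HFF} gives $d\Lambda/dv<0$. Also $\Lambda>r\to K^{-1/2}$ as $\gamma\downarrow0$, and $\Lambda\to0$ as $\gamma\to\infty$. So $\gamma_c$ exists and is unique.

Let $\mathfrak Q$ be convolution with $\rho_{iv/2}$. The self-adjoint operator $\mathfrak Q\fJ\mathfrak Q$ on $L^2(\RR)$ has a positive kernel and the positive eigenfunction $\mathfrak QF$, with eigenvalue $\Lambda$. By Schur's test, $\Lambda$ is its norm. On even functions it has the stated kernel.

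Replacing $\mathfrak c(t)$ by $-\ln t-2c_{\rm E}$ gives an operator of rank two, whose top eigenvalue is the expression in \eqref{eq:bounds}. By Lemma 1, the difference has norm at most $\frac2\pi\cdot0.6\cdot6v^{-4}$. \QED

\subsection{The sector $\pi/4\le\theta<\pi/2$}

\st{Proposition 3} \textsl{Let $K\ge4$. At a critical point with $\frac\pi4\le\theta<\frac\pi2$ one has $\partial_E\Lambda<0$.}

\pf{Proof} Put
\[
\tau=\frac uv=\tan\eps,\quad a=1+\tau^2,\quad a_*=\min(a,2),\quad m=1+4\tau^2,\quad S=\frac\tau a .
\]
We have $\tau=\frac{1+q}{1-q}\cot\theta$ and $v=|p|(1-q)\sin\theta$. Proposition 2 and \eqref{eq:beta} therefore give
\begin{equation}\label{eq:apriori}
\tau\le1.0501,\qquad\eps\le0.81,\qquad v^2\ge(1.56K)^2/a_*,\qquad0\le\beta\le0.2\,\eps .
\end{equation}
We use the variable $\kappa=kv$ and the norm $\|h\|^2=\int_0^\infty\kappa e^{-\kappa}h^2\,d\kappa$, and normalize $\|A\|=1$. By \eqref{eq:HFF} we must show that
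\[
I:=\int_0^\infty\kappa e^{-\kappa}\big[(A^2-B^2)\sin(\tau\kappa-\beta)-2AB\cos(\tau\kappa-\beta)\big]d\kappa>0 .
\]
Write $e^{i\tau\kappa}\phi=A_1+iB_1$. The equations $f=K\fP F$ and $F=\fJ f$ read
\begin{equation}\label{eq:AB}
A(\kappa)=\frac{2K}{\pi v}\int_0^\infty\mathfrak c\Big(\frac{\kappa\kappa'}{v^2}\Big)A_1e^{-\kappa'}d\kappa',\quad
B(\kappa)=\frac{2K}{\pi v}\int_0^\infty\mathfrak s\Big(\frac{\kappa\kappa'}{v^2}\Big)B_1e^{-\kappa'}d\kappa' .
\end{equation}

\smallskip
\textsl{Step 1: the odd part.} By Lemma 1, $|B|\le b\sqrt\kappa$, where
\[
b=s\int\sqrt\kappa\,e^{-\kappa}|B_1|\,d\kappa,\qquad s=\frac{2.4K}{\pi v^2}\le0.0785\,a_* .
\]
Now $B_1=A\sin\tau\kappa-B\cos\tau\kappa$ and $\int e^{-\kappa}\sin^2\tau\kappa\,d\kappa=2\tau^2/m$. Cauchy--Schwarz gives $b\le s(\tau\sqrt{2/m}+b)$, so
\[
b\le0.0932\,a_*\tau\sqrt{2/m},\qquad\|B\|^2\le2b^2\le0.029 .
\]
Next, $\int\kappa^2e^{-\kappa}\cos^2(\tau\kappa-\beta)\,d\kappa\le1+m^{-3/2}$. We also have $a^3(m^{-1}+m^{-5/2})\le2$, because with $a=(m+3)/4$ the left side is convex in $\ln m$, and the bound holds at $m=1$ and $m=5.42$.

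The term of $I$ containing $AB$ is therefore at most
\[
2b\sqrt{1+m^{-3/2}}\le0.3728\,a_*a^{-1/2}S\le0.53\,S
\]
in absolute value. The term containing $B^2$ is at most $2b^2\le0.139\,(\tau a/m)\,S\le0.06\,S$, since $\tau a/m$ increases with $\tau$ and stays below $0.41$.

\smallskip
\textsl{Step 2: the even part.} Replacing $\mathfrak c(t)$ by $-\ln t-2c_{\rm E}$ in \eqref{eq:AB} defines a function $A_0=\alpha(N-\ln\kappa)$. By Lemma 1, $|A-A_0|\le b'\kappa^{3/2}$, with
\[
b'\le\frac{1.2K}{\pi v^4}\sqrt2\,\|A_1\|\le0.00145\,a_*^2 .
\]
Here we used $\|A_1\|^2\le1+\|B\|^2$. In particular $\|A-A_0\|\le0.029$.

Since $|\sin(\tau\kappa-\beta)|\le\min(1,\tau\kappa+0.2\tau)$, replacing $A^2$ by $A_0^2$ in $I$ costs at most
\[
2.03\,b'\min(4.9,\,28\tau)\le0.00295\,a^3\min(4.9/\tau,\,28)\,S\le0.13\,S .
\]
For the last step, $a^3\min(4.9/\tau,28)\le44$. This is clear for $\tau\le0.4$, and on $[0.4,1.0501]$ it follows from the convexity of $a^3/\tau$.

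\smallskip
\textsl{Step 3: positivity fixes the shape.} With $X=(u-x)/v$, the function $A_1$ is the superposition $\int F(x)\cos(\kappa X)\,dx$. We have
\begin{align*}
\int_0^\infty e^{-\kappa}\cos\kappa X\,d\kappa&=\frac1{1+X^2}>0,\\
-\int_0^\infty e^{-\kappa}(c_{\rm E}+\ln\kappa)\cos\kappa X\,d\kappa&=\frac{\frac12\ln(1+X^2)+X\arctan X}{1+X^2}\ge0 .
\end{align*}
As $F>0$, it follows that $\alpha>0$ and $N\ge2\ln v-c_{\rm E}$.

Put $n_0=N-\psi(2)$ and $n=n_0+\frac12\ln a$. Then $n_0\ge2\ln v-1$, so \eqref{eq:apriori} gives $n_0\ge1.9$ and $n\ge2.29$.

\smallskip
\textsl{Step 4: the main term.} Let $\sigma=\psi'(2)=\pi^2/6-1$ and $\chi=2\eps-\beta$. Differentiating Euler's integral twice gives $\|A_0\|^2=\alpha^2(n_0^2+\sigma)$ and
\[
I_0:=\int\kappa e^{-\kappa}A_0^2\sin(\tau\kappa-\beta)\,d\kappa=\frac{\alpha^2}a\big[(n^2+\sigma-\eps^2)\sin\chi-2n\eps\cos\chi\big].
\]
Since $\ln a\ge\eps^2$, we have $n^2-\eps^2\ge n_0^2$. Also $2n\le0.88(n^2+\sigma-\eps^2)$ and $1.8\eps\le\chi\le1.62$. Hence
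\[
\frac{a\,I_0}{\|A_0\|^2}\ge\sin1.8\eps-0.88\,\eps\cos1.8\eps\ge0.92\,\eps+0.2\,\eps^3\ge0.8\tan\eps .
\]
The last two steps use Taylor's inequalities and $\tan\eps\le\eps+0.46\eps^3$ on $[0,0.81]$.

Thus $I_0\ge0.8\cdot0.971^2\,S\ge0.75\,S$, and
\[
I\ge(0.75-0.53-0.06-0.13)\,S>0 .
\]
\QED

\section{Monotonicity away from the band center}

In this section $K\ge4$, and $(E,\gamma)$ is a critical point with $0<\theta\le\pi/4$. By Proposition 2, $\mu>1$. So $q<1/16$, $Kq<1/4$ and $\beta'<0.253$.

\subsection{Reduction to a half-line}

The signed inversion $(\tilde\fJ h)(x)=h(1/x)/x$ is symmetric and unitary on $L^2(\RR)$. Unlike $\fJ$, it preserves analyticity. Let $F_-$ be the restriction of $F$ to $x<0$. Then
\begin{equation}\label{eq:split}
F=\tilde\fJ f+2F_-=K\tilde\fJ\fP F+2F_- .
\end{equation}

The kernel of $\fP(\tilde\fJ\fP)^{n-1}$ at $(-x,-y)$ is $-\frac1\pi\Im(1/\Delta_n)$, where
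\[
\Delta_1=w+x+y,\qquad\Delta_{n+1}(x,y)=(w+x)\,\Delta_n\Big(\frac{-1}{w+x},y\Big).
\]
This follows by induction, since $(\fP h)(-x)=h(w+x)$ for $h$ bounded and analytic in the upper half-plane. The recursion is solved by
\[
\frac1{\Delta_n}=\frac{(1-g^2)g^{n-2}\,\Pi}{1-g^{2n-2}\xi\eta},\qquad
\Pi=\frac1{(p+x)(p+y)},\quad\xi=\frac{g+x}{p+x},\quad\eta=\frac{g+y}{p+y}.
\]
For large $n$ these kernels have Hilbert--Schmidt norm $O(r^n)$, and their $w$-derivatives have norm $O(nr^n)$. As $Kr<1$, the Neumann series for $\mathfrak B=K\fP(1-K\tilde\fJ\fP)^{-1}$ converges and may be differentiated term by term.

By \eqref{eq:split}, $F=2(1-K\tilde\fJ\fP)^{-1}F_-$. Hence
\[
f=2\mathfrak BF_-,\qquad K\langle F,(d\fP)F\rangle=4\langle F_-,(d\mathfrak B)F_-\rangle .
\]
Define
\[
\cG(x,y)=\sum_{n\ge1}\frac{K^n}{\Delta_n},\qquad\cL_0h=-\Im h,\qquad\cL_1h=\Im\big(e^{-i\beta'}\partial_ph\big).
\]
Together with \eqref{eq:HF}, these identities say that, with a positive constant $c$,
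\begin{align}
f(-x)&=\frac2\pi\int_0^\infty\cL_0\cG(x,y)\,F(-y)\,dy,\label{eq:half0}\\
\partial_E\Lambda&=-c\int_0^\infty\!\!\int_0^\infty\cL_1\cG(x,y)\,F(-x)F(-y)\,dx\,dy.\label{eq:half1}
\end{align}
Since $F>0$, it suffices to show that $\cL_1\cG>0$.

The kernel $\cG$ is symmetric, so we assume $0\le x\le y$. For $n\ge2$, expand $1/\Delta_n$ in powers of $\xi\eta$ and sum the leading terms over $n$. Partial fractions give
\begin{equation}\label{eq:dec}
\cG=\frac M{p-K}+\Big[\frac K{w+x+y}-\frac M{p+y}\Big]+\frac{K(Kx+1)}{K+x}\,\Pi+Kg\Pi+R,
\end{equation}
where
\[
M=\frac{K(K^2-1)}{(K+x)(K+y)},\qquad
R=\sum_{n\ge2}\sum_{j\ge1}K^n(1-g^2)g^{n-2}\,\Pi\,(g^{2n-2}\xi\eta)^j .
\]

For real $c$ let $\theta_c=\arg(p+c)$, and let $h_j(c)=\cL_j[1/(p+c)]$. Explicitly,
\[
h_0(c)=\frac{\sin\theta_c}{|p+c|},\qquad h_1(c)=\frac{\sin(2\theta_c+\beta')}{|p+c|^2}.
\]
We write $\theta_*=\theta_{-K}$ and
\[
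D=\frac{|p-K|^2}{|p|^2}=\frac{\sin^2\theta}{\sin^2\theta_*}.
\]
Since $D\le1-\sqrt2/\mu+1/\mu^2$, we have
\begin{equation}\label{eq:D}
D<1,\qquad D/\mu\le2-\sqrt2<0.586 .
\end{equation}

\subsection{Two estimates}

\st{Lemma 2} \textsl{The remainder satisfies}
\[
|\cL_0R|\le3.4\,K^2q\,|\Pi|\sin\theta,\qquad|\cL_1R|\le K^2r^3|\Pi|\min(3.4,\,21\sin\theta).
\]

\pf{Proof} Expand $R$, with real coefficients, in monomials $\omega=g^i(p+x)^{-j}(p+y)^{-l}$. Put $t=|p|/|p+x|$ and $t'=|p|/|p+y|$, and give $\omega$ the weight $W=i+jt+lt'$. We have $\sin\theta_x=t\sin\theta$, and $\sin\beta'\le\frac23\sin\theta$ by \eqref{eq:beta}. Therefore
\[
|\cL_0\omega|\le W|\omega|\sin\theta,\qquad|\cL_1\omega|\le rW|\omega|\min\big(1,(W+\tfrac53)\sin\theta\big).
\]
Now $W\le1.227\,e^{0.3W}$ and $W(W+\frac53)\le7.61\,e^{0.3W}$. It remains to sum $|\omega|e^{0.3W}$ with the absolute values of the coefficients.

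Put $\tilde r=e^{0.3}r$. Since $|p+x|\ge x+|p|\cos\theta$,
\[
\frac{x+\tilde r}{|p+x|}\le1-t\cos\theta+e^{0.3}qt\le e^{-0.6t}.
\]
This absorbs the exponential weights of $\xi$ and of the factor $1/(p+x)$ in $\Pi$. The same holds for $y$. The sum is thus at most
\[
|\Pi|\,\frac{K^2\tilde r^2(1+\tilde r^2)}{(1-\tilde r^2)(1-K\tilde r^3)}\le2.71\,K^2q\,|\Pi| .
\]
\QED

\st{Lemma 3} \textsl{The square bracket in \eqref{eq:dec} satisfies $\cL_0[\,\cdot\,]\ge-2qMh_0(y)$. If $\Re p\ge K$, it also satisfies $\cL_1[\,\cdot\,]\ge-0.41\,Mh_1(y)$.}

\pf{Proof} We have $v=(1-q)\Im p$ and $1-q>1-K^{-2}$. Also
\[
|w+x+y|\le(1+q)(1+x/K)\,|p+y| .
\]
Since $x\le y$, this gives $\cL_0[K/(w+x+y)]\ge(1+q)^{-2}Mh_0(y)$, which implies the first claim.

Now let $\Re p\ge K$. Put $\varsigma=x/(K+y)$ and $\vartheta=\arg(w+x+y)$. Then
\[
\cL_1\frac1{w+x+y}=\frac{|1-g^2|\sin(2\vartheta+\beta)}{|w+x+y|^2},\qquad|w+x+y|\le(1+q)(1+\varsigma)|p+y| .
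\]
Comparing tangents, and using the concavity of $\arctan$,
\[
\theta_y\ge\vartheta\ge\frac{1-q}{(1+q)(1+\varsigma)}\,\theta_y .
\]
Also $\tan(\beta'-\beta)\le K^{-1}\tan\beta'$, so $\beta\ge0.74\,\beta'$. By the concavity of the sine on $[0,\pi]$,
\[
\sin(2\vartheta+\beta)\ge\frac{0.74}{1+\varsigma}\,\sin(2\theta_y+\beta').
\]
Therefore
\[
\cL_1\frac K{w+x+y}\ge\frac{0.74}{(1+q)^2}\,\frac{(1+x/K)(1+y/K)}{(1+\varsigma)^3}\,Mh_1(y).
\]
The second fraction is smallest at $y=x$. There it equals $(1+t)^5/(1+2t)^3$ with $t=x/K$, which is at least $0.904$. The product of the two fractions is at least $0.59$. \QED

\subsection{The sector $0<\theta\le\pi/4$}

We first use \eqref{eq:half0} to keep critical points away from the pole $p=K$.

\st{Proposition 4} \textsl{One has $|p-K|^2\ge1.35\,K\Im p$ and $\theta_*\le1.352$. In particular $\Re p>K$.}

\pf{Proof} Both $\cL_0\Pi$ and $\cL_0(g\Pi)$ are nonnegative, because $3\theta<\pi$. Moreover,
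\[
|\Pi|(K+x)(K+y)\le\cos^{-2}(\theta/2)\le1.172,\qquad h_0(y)\le h_0(0)=Dh_0(-K).
\]
Lemmas 2 and 3, with \eqref{eq:D}, give
\[
\cL_0\cG\ge M\Big[h_0(-K)-\Big(2q+\frac{0.266}\mu\Big)h_0(0)\Big]\ge0.77\,Mh_0(-K).
\]
Insert this in \eqref{eq:half0} and integrate against $dx/(1+Kx)$. We have
\[
\int_0^\infty\frac{f(-x)}{1+Kx}\,dx=\int_0^\infty\frac{F(-y)}{K+y}\,dy,\qquad
\int_0^\infty\frac{dx}{(K+x)(1+Kx)}=\frac{2\ln K}{K^2-1}.
\]
The result is $1\ge0.77\cdot\frac4\pi\ln K\cdot K\Im p/|p-K|^2$, which implies the first claim.

By the law of sines, that claim reads $\sin\theta\ge1.35\sin\theta_*\sin(\theta_*-\theta)$. Also $\theta_*<(\pi+\theta)/2$, because $|p|>K$. If $\theta_*>\pi/4$, it follows that
\[
\tfrac1{\sqrt2}\ge1.35\sin\theta_*\sin(\theta_*-\tfrac\pi4)=0.675\big(\tfrac1{\sqrt2}-\cos(2\theta_*-\tfrac\pi4)\big).
\]
Hence $\theta_*\le1.352$. \QED

\st{Proposition 5} \textsl{$\cL_1\cG(x,y)>0$ for all $x,y\ge0$. Consequently $\partial_E\Lambda<0$.}

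\pf{Proof} As $\Re p>K$, we now have $|\Pi|(K+x)(K+y)\le1$. Also $\cL_1\Pi\ge0$, because $3\theta+\beta'<\pi$.

\smallskip
\textsl{Case $\theta_*\le0.65$.} Then $\theta<0.65$, so $4\theta+\beta'<\pi$ and $\cL_1(g\Pi)\ge0$. Since $2\theta_*+\beta'<\pi/2$,
\[
h_1(y)\le h_1(0)\le Dh_1(-K),\qquad h_1(0)\ge q\sin2\theta\ge1.592\,q\sin\theta .
\]
Lemmas 2 and 3, with \eqref{eq:D}, give
\[
\cL_1\cG\ge M\Big[h_1(-K)-\Big(0.41+\frac{0.88}\mu\Big)h_1(0)\Big]\ge0.07\,Mh_1(-K)>0 .
\]

\textsl{Case $0.65\le\theta_*\le1.352$.} By Proposition 4, $|p-K|\ge1.35K\sin\theta_*$. Hence
\[
\mu^2\ge1+1.35^2\sin^2\theta_*+1.35\sin2\theta_* .
\]
The right side is concave on this interval, and its endpoint values give $\mu\ge1.72$. So $\beta'\le0.085$. Next,
\[
h_1(-K)=\frac qD\sin(2\theta_*+\beta')\ge2q\sin^2\theta_*\,\sin(2\theta_*+\beta')\ge0.65\,q .
\]
For the last step, the expression is log-concave in $(\theta_*,\beta')$, so it suffices to check the four corners of the rectangle.

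The possibly negative terms are bounded as follows.

The square bracket contributes at least $-0.41Mq$, by Lemma 3 and $h_1(y)\le q$.

The remainder contributes at least $-3.4Mq/(15\mu)\ge-0.14Mq$, by Lemma 2.

The three terms of $\cL_1(Kg\Pi)$ involve sines of angles in $[0,\pi+\beta']$. So they contribute at least $-3Kq|\Pi|\sin\beta'\ge-0.02Mq$.

\noindent
Altogether $\cL_1\cG\ge0.08\,Mq>0$.

In both cases \eqref{eq:half1} gives $\partial_E\Lambda<0$. \QED

\section{From $\Lambda(E,\gamma)$ to $E_c(\gamma)$}

\pf{Proof of Theorem 3} Combine Propositions 3 and 5. \QED

\pf{Proof of Theorem 1} Let $\gamma_c$ be as in Theorem 4. By Theorem 3, the function $E\mapsto K\Lambda(E,\gamma)-1$ has negative derivative at each of its positive zeros. So it has at most one positive zero. By Proposition 1 it is negative for large $E$.

If $\gamma<\gamma_c$, the function is positive at $E=0$. It therefore has exactly one positive zero $E_c(\gamma)$, which is analytic in $\gamma$ by the implicit function theorem.

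If $\gamma>\gamma_c$, the function is negative at $E=0$. A first positive zero would have nonnegative derivative, so there is none.

If $\gamma=\gamma_c$, then $K\Lambda\le1$ everywhere by continuity. A positive zero would force $K\Lambda>1$ just to its left. So $E=0$ is the only critical energy.

Claims (i) and (ii) now follow from Theorem 2 and the evenness of $\Lambda$, since the finitely many critical energies carry no continuous spectrum. Finally, $E_c$ is bounded, by Proposition 1. Any limit point of $E_c(\gamma)$ as $\gamma\uparrow\gamma_c$ is critical at $\gamma_c$, which proves (iii). \QED

\pf{Proof of Corollary 1} At $(E_c(\gamma),\gamma)$ we have $|p|>K$ and $\gamma=(1-Kq)\Im p$. So $\gamma\le\Im p\le\frac43\gamma$, and $\theta\le\pi/4$ for small $\gamma$. Proposition 4 then gives $\Re p-K\ge\sqrt{K\gamma}$ for small $\gamma$. Hence
\[
E_c=\Re p+\frac K{\Re p}-O(\gamma^2)\ge K+1+\tfrac34\sqrt{K\gamma}-O(\gamma^2).
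\]
On the other hand, at weak disorder the spectrum is pure point for $|E|$ above a threshold that tends to $K+1$ as $\gamma\downarrow0$ (\cite{Aiz}; see \cite[Sec.~1.2.2]{AW}). Thus $E_c(\gamma)\to K+1$. \QED

\section{Summary and Outlook}

\subsection{Summary}

For the Lloyd model with $K\ge4$, the extended phase is a single simply connected region $|E|<E_c(\gamma)$, $0<\gamma<\gamma_c$, and everything outside it is localized (Theorem 1). The band center is the last energy to localize, at a disorder determined by the variational principle of Theorem 4.

The results relate to the literature as follows. The transfer operator and the criterion $K\Lambda=1$ are due to \cite{AAT}. Miller and Derrida \cite{MD} studied the Cauchy mobility edge numerically and at weak disorder. The argument by contradiction in the second half of Theorem 2 is that of \cite{Bapst,AL}, and its essential input is the theorem of \cite{AW}.

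Aggarwal and Lopatto \cite{AL} were the first to obtain mobility edges for the Anderson model on the tree, and they did so from a Krein--Rutman eigenvalue and its local monotonicity. Their class of densities is much larger than ours. For Cauchy disorder, Theorem 1 goes beyond their result in three respects. The condition on the degree is the explicit one $K\ge4$. Every disorder strength is covered, including weak disorder and the neighborhood of $\gamma_c$. The critical disorder is shown to be unique. Theorem 3 also answers, for this model, the question of \cite[Sec.~2.5]{AW} whether the borderline set is a curve.

From \cite{KAY} we took the plan of the proof: describe the critical set by a Perron eigenvalue, and obtain a unique critical value from the sign that the eigenvector imposes on the perturbation formula. The half-line resummation \eqref{eq:half0}--\eqref{eq:half1} and the logarithmic profile estimate in Proposition 3 appear to be new.

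\subsection{Outlook}

We have not proved Conjecture 1 for $K=2$ and $K=3$. Theorems 2 and 4 hold in these cases, but the lower bounds on $|p|$ at critical points are too weak for the estimates in Propositions 3 and 5. Sharper lower bounds on $\Lambda$ are the natural first step. For densities other than the Cauchy law, the real fixed point of \eqref{eq:rec} is not explicit, and its dependence on $E$ would have to be controlled as well.

\end{document}
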